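\documentclass[12pt]{amsart}

\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\rat}{\dashrightarrow}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Exc}{Exc}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title{$K$-equivalent fourfolds and flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $K$-equivalence between smooth projective fourfolds is a composition of flops of algebraic spaces. We also construct $K$-equivalent fourfolds of general type that are not connected by projective flops, so that the projective form of Kawamata's factorization conjecture fails in the lowest possible dimension. From dimension five on, non-projective flops do not suffice either.
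\end{abstract}

\maketitle

\section{Introduction}

A birational map $X \rat X'$ of smooth complex projective varieties is a \emph{$K$-equivalence} if the canonical divisors of $X$ and $X'$ have the same pullback to a common resolution. The basic examples are flops. Kawamata proved that every $K$-equivalence of threefolds is a composition of flops \cite[\S 4]{kawamataequiv}, following Koll\'ar's treatment of minimal threefolds \cite{kollarflops}, and conjectured the same in every dimension \cite{kawamatasurvey}; see also \cite{wang}. This would reduce the derived equivalence of $K$-equivalent varieties to the case of a single flop.

We settle the problem for fourfolds. The answer depends on whether flops are required to be projective. By a \emph{space} we mean a normal irreducible algebraic space proper over $\C$, or equivalently a normal compact Moishezon space \cite[\S 7]{artin}. A \emph{flop} is a diagram $X \xrightarrow{f} Y \xleftarrow{f^+} X^+$ of nontrivial small birational morphisms of spaces, where $K_Y$ is $\Q$-Cartier and some $f$-antiample divisor has $f^+$-ample strict transform. It is \emph{projective} if all three spaces are.

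\begin{theoremA}
Every $K$-equivalence between smooth projective fourfolds is a composition of flops. The intermediate spaces can be taken $\Q$-factorial and terminal, and the flopping contractions of relative Picard number one.
\end{theoremA}

Call a morphism a \emph{$K$-trivial contraction} if it contracts at least one curve, and every curve it contracts has canonical degree zero. Every flop begins with such a morphism.

\begin{theoremB}
For every $n \geq 4$ there are $K$-equivalent, non-isomorphic smooth projective $n$-folds $X$ and $X'$ of general type, neither of which has a $K$-trivial contraction to a projective variety. If $n \geq 5$, neither has a $K$-trivial contraction to any complex space.
\end{theoremB}

Thus factorization into projective flops holds exactly in dimensions at most $3$, and factorization into arbitrary flops holds exactly in dimensions at most $4$. The proof of Theorem~A is a minimal model program with scaling that ignores all curves of nonzero canonical degree. Its contractions are built in three steps, carried out in Lemmas \ref{shape}, \ref{surfaces} and \ref{contraction}.
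\begin{enumerate}
\item On each surface in the indeterminacy locus $Z$, the canonical class is numerically trivial or is pulled back from a curve.
\item The curves selected by the scaling can be contracted on the normalization of each subvariety of $Z$.
\item These contractions glue, one jump of a multiplier ideal at a time, to contractions of arbitrarily large thickenings of $Z$, and hence of the fourfold.
\end{enumerate}

In arbitrary dimension, factorization into projective flops is known when the canonical class is nef \cite{kawamataflops}. The $K$-equivalences resolved by one smooth blow-up on each side were described by Kanemitsu \cite{kanemitsu}. The minimal model program extends to projective morphisms of algebraic spaces \cite{villalobos}, but here there is no given base over which to run it. Zhang and Zhang recently disproved the part of Kawamata's derived category conjecture that concerns inequalities of canonical divisors \cite{zhang}; our examples concern equalities.

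Several of our tools have familiar origins. The filtration in step (3) comes from the Kawamata--Shokurov method \cite{kmm}, and the passage from thickenings to the ambient space follows Artin, Fujiki and Keel \cite{artin, fujiki, keel}. Step (2) uses a weak form of Kawamata's subadjunction \cite{subadjunction}, which we prove directly. Termination is adapted from \cite[Theorem 5-1-15]{kmm}. The examples are blow-ups of complete intersections in a bundle of toric varieties. As in Hironaka's non-projective threefold, the obstruction to projectivity is a numerical relation among curves; contractible classes that are not extremal were studied in the toric setting by Casagrande \cite{casagrande}.

\section{The factorization}

Fix a $K$-equivalence $X_0 \rat X'$ of smooth projective fourfolds. It is an isomorphism in codimension one, since exceptional divisors over a smooth variety have positive discrepancy. Let $H'$ be an ample Cartier divisor on $X'$. Let $H = \sum h_j A_j$, where the $A_j$ are ample divisors forming a basis of $N^1(X_0)_\Q$ and the $h_j > 0$ are linearly independent over $\Q$. We use the same letters for strict transforms, and put
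\[ H_t = (1-t)H + tH'. \]
The negativity lemma and the relative vanishing and basepoint-free theorems \cite{km} are \'etale local on the base, so we may apply them to projective morphisms of algebraic spaces.

A \emph{model} is a $\Q$-factorial space $X$ with a birational map $X \rat X'$ that is an isomorphism in codimension one and preserves all discrepancies. A model is terminal, hence smooth in codimension two. Let $Z \subset X$ be the indeterminacy locus, so that $\dim Z \leq 2$. Since $X'$ is smooth, the small morphism $X \setminus Z \to X'$ is an open immersion. Let $\Gamma$ be the normalized graph, with projections $p : \Gamma \to X$ and $q : \Gamma \to X'$, and set
\[ G = p^*H' - q^*H'. \]
This divisor is exceptional for both $p$ and $q$, and $-G$ is $p$-ample. By the negativity lemma it is effective, with support $p^{-1}(Z)$. A subvariety of $X$ is \emph{$K$-trivial} if $K_X$ is numerically trivial on it.

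\begin{lemma}\label{shape}
If $Z$ is nonempty, it contains a $K$-trivial curve $C$ with $H' \cdot C < 0$. If $S$ is the normalization of a surface in $Z$, then $K_X|_S$ is numerically equivalent to zero or to a nonzero multiple of the fiber of a fibration of $S$ over a curve.
\end{lemma}

\begin{proof}
If $G \neq 0$, the negativity lemma gives a curve contracted by $q$ on which $G$ is negative. Its image in $X$ is the required curve.

Let $G_0$ be a component of $G$ dominating a surface $S_0 \subset Z$. Since $p^*K_X = q^*K_{X'}$ and $\dim q(G_0) \leq 2$, we have $(p^*K_X)^2 \cdot q^*H' \cdot G_0 = 0$. As $q^*H'$ is $p$-ample, this gives $K_X^2 \cdot S_0 = 0$. The fibers of $q|_{G_0}$ have positive dimension and map finitely to $X$, so $S_0$ is covered by $K$-trivial curves. On a resolution of $S$ we therefore have an irreducible curve $C$ that moves in a family and satisfies $K_X \cdot C = 0$. If $K_X|_S \not\equiv 0$, the Hodge index theorem shows that $C^2 = 0$ and that $K_X$ is proportional to $C$. The deformations of $C$ are then the fibers of a fibration. It descends to $S$, because the exceptional curves of the resolution have degree zero against $K_X$.
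\end{proof}

Say that $H_t$ is \emph{positive} on $X$ if it is ample on every $K$-trivial subvariety of $Z$. The Nakai--Moishezon criterion holds for $\R$-divisors on proper algebraic spaces \cite{fujinomiyamoto}, so this means that $H_t^{\dim V} \cdot V > 0$ for all such subvarieties $V$. By Lemma~\ref{shape}, the $K$-trivial curves of $Z$ that lie on no $K$-trivial surface of $Z$ fall into finitely many numerical classes. Positivity is thus a condition on finitely many surfaces and curves, and is open in $t$.

Suppose now that $Z \neq \emptyset$ and that $H_{t_0}$ is positive, with $0 \leq t_0 < 1$. Let $t$ be the supremum of the values for which positivity holds. Then $t_0 < t < 1$ by Lemma~\ref{shape}, and $H_t$ is nef on every $K$-trivial subvariety of $Z$. Call a curve $C \subset Z$ \emph{null} if
\[ K_X \cdot C = H_t \cdot C = 0. \]
Null curves have $H' \cdot C < 0$. We wish to contract them, although $H_t$ may be negative on other curves of $Z$ and $X$ need not be projective.

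We first filter the thickenings of $Z$. Take a projective resolution $g : W \to X$ that factors through $\Gamma$, is an isomorphism off $Z$, and makes $g^{-1}(Z)$ a simple normal crossing divisor. Write $G$ also for its pullback to $W$. Choose an effective $\R$-divisor $P$ with support $g^{-1}(Z)$ such that $-P$ is $g$-ample and the coefficients of $P$, together with $1$, are linearly independent over $\Q$. For rational $\eps > 0$ and real $c \geq 0$ put
\[ G_\eps = G + \eps P, \qquad \cJ_c = g_*\cO_W(\lceil K_{W/X} - cG_\eps \rceil) \subset \cO_X, \]
and let $Z_c$ be the subspace defined by $\cJ_c$. Then $Z_0$ is empty, and $Z_c$ has support $Z$ for large $c$.

The round-up changes at a discrete set of values of $c$. By the choice of $P$, at each of them just one coefficient drops, say that of $E$. Let $c^-$ be slightly less than $c$, and put $M = \lceil K_{W/X} - c^-G_\eps \rceil$. By adjunction,
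\begin{equation}\label{adj}
M|_E \equiv K_E + \Delta - (g^*K_X + cG_\eps)|_E,
\end{equation}
where $\Delta$ has simple normal crossing support and coefficients in $[0,1)$. Let $E \to S \to g(E)$ be the Stein factorization, and let $\cK$ be the pushforward of $\cO_E(M)$ to $S$. We identify sheaves on $S$ with their pushforwards to $X$, and write $g$ also for the map $E \to S$.

\begin{lemma}\label{jump}
We have $\cJ_{c^-}/\cJ_c = \cK$. If $\cK \neq 0$, then one of the following holds.
\begin{itemize}
\item[(a)] $g(E) \subset Z_{c^-}$, and $\cK$ is a square-zero ideal of $\cO_{Z_c}$.
\item[(b)] $g(E) \not\subset Z_{c^-}$, the space $S$ is the normalization of $g(E)$, and $\cK$ is the ideal of the preimage $V \subset S$ of $Z_{c^-}$. Moreover $Z_c$ is the pushout of $Z_{c^-} \leftarrow V \to S$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $-G_\eps$ is $g$-ample, Kawamata--Viehweg vanishing gives $R^1g_*\cO_W(M-E) = 0$, and the first claim follows. If $g(E) \subset Z_{c^-}$, then the functions in $\cJ_{c^-}$ vanish on $E$ and so annihilate $\cK$. This is (a).

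Otherwise the coefficient of $E$ in $M$ is nonnegative. If it were positive, we would have $\cJ_c = \cJ_{c^-}$. So it is zero, and the surjection $\cJ_{c^-} \to \cK$ is restriction of functions to $E$. Thus $\cK$ is a nonzero ideal of $\cO_S$ contained in $\cO_{g(E)}$, which forces $S \to g(E)$ to be birational. The surjections $\cO_{Z_c} \to \cO_{Z_{c^-}}$ and $\cO_S \to \cO_V$ have the same kernel $\cK$, so $\cO_{Z_c} = \cO_{Z_{c^-}} \times_{\cO_V} \cO_S$.
\end{proof}

We will choose $\eps$ using the following observation, which holds because $g^*H' - G$ is nef and $-P$ is $g$-ample.
\begin{itemize}
\item[($\ast$)] If $A$ is ample relative to a morphism $S \to \bar S$, then $g^*(H'+A) - G_\eps$ is ample on $E$ relative to $\bar S$ for all small $\eps$.
\end{itemize}

\begin{lemma}\label{surfaces}
Let $S$ be a space with a finite morphism to $Z$. There is a morphism $h : S \to \bar S$, with $h_*\cO_S = \cO_{\bar S}$, that contracts exactly the curves lying over null curves, and $-H'$ is $h$-ample. If $S$ is a surface with $K_X|_S \equiv 0$ and $h$ is birational, then $(H_t|_S)^2 > 0$.
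\end{lemma}

\begin{proof}
By Stein factorization we may assume that $S$ is the normalization of its image. Only the case of a surface needs proof. When the fibers of $h$ have dimension at most one, the relative ampleness of $-H'$ is automatic.

Suppose that $K_X|_S \not\equiv 0$. The null curves lie in fibers of the fibration of Lemma~\ref{shape}, and $H_t$ is nonnegative on all components of fibers. If the general fiber is null, so is every component, and we take $h$ to be the fibration. If not, the null curves make up proper subsets of finitely many fibers. They are then negative definite, and can be contracted by the Grauert--Artin criterion \cite[\S 6]{artin}.

Suppose that $K_X|_S \equiv 0$. Then $H_{t_0}$ is ample on $S$, and $L = H_t|_S$ is nef. If $L \equiv 0$, then $-H'$ is ample on $S$ and we take $h$ constant. If $L^2 > 0$, the null curves are negative definite by the Hodge index theorem, and again contractible. There remains the case $L^2 = 0$, $L \not\equiv 0$. Here $H_{t_0} \cdot L > 0$, and so $H' \cdot L < 0$. We claim that $K_S \cdot L < 0$.

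Choose a small ample class $A$ on $S$ such that $N = H'|_S + A$ satisfies $N \cdot L < 0$. By ($\ast$), we may assume that $g^*N - G_\eps$ is ample on each component of $G$ dominating $S$. Consider the value $c > 0$ at which $Z_c$ first contains the image of $S$. Case (b) of Lemma~\ref{jump} applies, so $\cK \subset \cO_S$. Let $\Sigma \subset S$ be a general member of a very ample linear system, and let $T \subset E$ be its preimage, a smooth projective surface. Then $\cL = g_*\cO_T(M) = \cK|_\Sigma$ is a line bundle of degree at most zero. By \eqref{adj},
\[ M|_T + g^*(K_\Sigma - \cL) \equiv K_T + \Delta|_T + c(g^*N - G_\eps)|_T + g^*\bigl((K_S - cN)|_\Sigma - \cL\bigr). \]
The left side pushes forward to $K_\Sigma$, so it has nonzero $H^1$. By Kawamata--Viehweg vanishing, the last term is not nef. Hence $K_S \cdot \Sigma < cN \cdot \Sigma$. Letting the ray of $\Sigma$ tend to that of $L$ gives $K_S \cdot L \leq cN \cdot L < 0$, as claimed.

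Take the ray of $\Sigma$ close enough to that of $L$ that $K_S \cdot \Sigma < 0$. For any nef $\R$-divisor $D$, the Miyaoka--Mori theorem \cite[Theorem II.5.8]{kollarrational} gives a rational curve $C$ through each point of $\Sigma$ with
\[ D \cdot C \leq 4\,\frac{D \cdot \Sigma}{-K_S \cdot \Sigma}. \]
For $D = aL + A$, the right side tends to $4(A \cdot L)/(-K_S \cdot L)$ as $\Sigma$ approaches $L$, and this limit is independent of $a$. Curves of bounded $A$-degree lie in finitely many numerical classes, so taking $a$ large shows that $S$ is covered by curves with $L \cdot C = 0$. As in Lemma~\ref{shape}, $L$ is then proportional to the fiber of a fibration, which we take to be $h$.
\end{proof}

\begin{lemma}\label{contraction}
Null curves exist, and there is a small birational morphism of spaces $f : X \to Y$ that contracts exactly the null curves. The divisor $-H'$ is $f$-ample.
\end{lemma}

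\begin{proof}
If there were no null curves, the last assertion of Lemma~\ref{surfaces} would make $H_t$ positive, contrary to the choice of $t$.

For each component $E$ of $G$ on $W$, let $S$ be as in Lemma~\ref{jump} and $h : S \to \bar S$ as in Lemma~\ref{surfaces}. By ($\ast$) with $A = -H'$, we may fix $\eps$ so that $-G_\eps$ is ample on every $E$ relative to $\bar S$. Since $K_X$ is numerically trivial over $\bar S$, equation \eqref{adj} and relative vanishing give $R^1(hg)_*\cO_E(M) = 0$. Therefore, at every jump,
\begin{equation}\label{van}
R^1h_*\cK = 0.
\end{equation}

We construct by induction morphisms $f_c : Z_c \to Y_c$ to proper algebraic spaces, with $f_{c*}\cO_{Z_c} = \cO_{Y_c}$, that contract exactly the null curves in $Z_c$. Suppose that $f_{c^-}$ is given and that $\cK \neq 0$.

In case (a) of Lemma~\ref{jump}, the map $S \to Y_{c^-}$ is $h$ followed by a finite morphism. So $R^1f_{c^-*}\cK = 0$ by \eqref{van}. It follows that $f_{c^-*}\cO_{Z_c}$ is a square-zero extension of $\cO_{Y_{c^-}}$ by a coherent sheaf. It defines the required thickening $Y_c$ of $Y_{c^-}$.

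In case (b), equation \eqref{van} shows that $\cO_{\bar S} \to h_*\cO_V$ is surjective. Thus $h_*\cO_V = \cO_{\bar V}$ for a closed subspace $\bar V \subset \bar S$. The maps $V \to \bar V$ and $V \to Y_{c^-}$ contract the same curves, so the second factors through a finite morphism $\bar V \to Y_{c^-}$. The pushout of a closed immersion and a finite morphism exists as an algebraic space, and the maps to it are finite \cite[Theorem 6.1]{artin}. We obtain a morphism
\[ Z_c = Z_{c^-} \sqcup_V S \longrightarrow Y_{c^-} \sqcup_{\bar V} \bar S, \]
and let $f_c$ be its Stein factorization. This completes the induction. By Lemma~\ref{surfaces}, $-H'$ is ample on each component of each fiber of $f_c$, and hence is $f_c$-ample.

We now use Fujiki's blowing-down theorem \cite[Theorem 2]{fujiki}. Let $D$ be an effective Cartier divisor on a complex space, and $\rho : D \to \bar D$ a proper surjection. If $\cO_D(-D)$ is $\rho$-ample and $R^1\rho_*\cO_D(-kD) = 0$ for all $k > 0$, the theorem extends $\rho$ to a proper modification of the ambient space that is an isomorphism off $D$.

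Let $D$ be a positive Cartier multiple of $G$ on $\Gamma$. For large $c$, the map $D \to X$ factors through $Z_c$. Let $\rho$ be the Stein factorization of $D \to Y_c$; as sets, its fibers do not depend on $c$ or on the multiple. The class $-G = q^*H' - p^*H'$ is $\rho$-ample, because $\Gamma \to X \times X'$ is finite. By Serre vanishing, $R^1\rho_*\cO_D(-kD) = 0$ for all $k \geq m$, say. For $j > 0$, the sheaf $\cO_{mD}(-jmD)$ is filtered by these sheaves, so Fujiki's theorem applies to $mD$. After normalizing its target we obtain $\Gamma \to Y$, with $Y$ a normal compact Moishezon space. This map contracts the fibers of $p$, and so descends to the required morphism $f$. It is small because it is an isomorphism off $Z$.
\end{proof}

\begin{lemma}\label{flop}
The contraction $f$ has relative Picard number one, and it has a flop $f^+ : X^+ \to Y$ for which $H'$ is $f^+$-ample. The space $X^+$ is a model, on which $H_{t'}$ is positive for $t'$ slightly greater than $t$.
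\end{lemma}

\begin{proof}
If $C$ and $C'$ are null, the rational $1$-cycle $(H' \cdot C')C - (H' \cdot C)C'$ is orthogonal to $H'$ and to $H_t$, hence to $H$. By the choice of the $h_j$, it is orthogonal to every $A_j$. These span the divisors on $X$ up to numerical equivalence, since numerical triviality is preserved by small maps of $\Q$-factorial spaces. So all null curves are numerically proportional.

As $f$ is birational and $K_X$ is numerically trivial over $Y$, the basepoint-free theorem shows that every divisor numerically trivial over $Y$ is the pullback of a $\Q$-Cartier divisor. \'Etale locally on $Y$, we may write $H' \sim D \geq 0$, and $f$ is a small contraction on which $K_X + \delta D$ is antiample, with $(X, \delta D)$ klt for small $\delta > 0$. The algebra $\bigoplus_{m \geq 0} f_*\cO_X(mH')$ is therefore finitely generated, by the existence of klt flips \cite{bchm}. Its Proj is the flop $X^+$. Every divisor on $X^+$ is the sum of a multiple of $H'$ and a pullback from $Y$, and both canonical classes are pulled back from $Y$. Thus $X^+$ is a model. Its indeterminacy locus $Z^+$ maps into $f(Z)$.

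Write $H_t = f^*L$. A subvariety of $f(Z)$ on which $K_Y \equiv 0$ is the generically finite image of a $K$-trivial subvariety of $Z$. By Lemma~\ref{surfaces}, $L$ has positive top self-intersection on it. So $L$ is ample on every such subvariety. Hence $(f^+)^*L + \delta H'$ is ample on any given $K$-trivial subvariety of $Z^+$ for small $\delta > 0$. Only finitely many subvarieties have to be checked, and the last claim follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
The ample divisor $H_0$ is positive on $X_0$. Lemmas \ref{contraction} and \ref{flop} give a sequence of flops $X_0 \rat X_1 \rat \cdots$, which stops only when $X_i \rat X'$ is a morphism, and hence an isomorphism. We must show that it stops.

For a divisor $F$ over $X'$, let $m_i(F) \geq 0$ be the coefficient of $F$ in the pullback of the divisor $G$ attached to $X_i$. By the negativity lemma $m_{i+1}(F) \leq m_i(F)$, with strict inequality if the center of $F$ lies in the flopped locus $\Exc(f_i^+)$. Suppose that $\Exc(f_i^+)$ contains a surface. Since $X_{i+1}$ is smooth at its generic point, blowing it up gives a divisor $F$ of discrepancy $1$, with $m_{i+1}(F)$ an integer. Also $m_0(F) > 0$, so the center of $F$ on $X_0$ lies in the indeterminacy locus. Over a smooth variety, the divisors of discrepancy $1$ are those obtained by blowing up subvarieties of codimension two. So there are only finitely many possible $F$. Each occurs finitely often, because the nonnegative integer $m_{i+1}(F)$ drops from one occurrence to the next.

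We may therefore assume that $\dim \Exc(f_i^+) \leq 1$ for all $i$. On the normalized graph of $X_i \rat X_{i+1}$, the two pullbacks of $H'$ differ by a nonzero divisor. Its support has dimension three and maps finitely to $\Exc(f_i) \times \Exc(f_i^+)$, so $\Exc(f_i)$ contains a surface. Each flop now lowers the number of surfaces in the indeterminacy locus, and the sequence is finite.
\end{proof}

\section{The example}

We begin afresh with notation. Let $(\C^*)^3$ act on $\A^8$ with the following weights, whose three coordinates we call $s$, $a$ and $b$.
\[
\begin{array}{c|rrrrrrrr}
 & u_1 & u_2 & v_1 & v_2 & w_1 & w_2 & x_1 & x_2 \\ \hline
s & 0 & 0 & -1 & -1 & 1 & 1 & 0 & 0 \\
a & 1 & 0 & 1 & 0 & -2 & 0 & 1 & -1 \\
b & 0 & 1 & 0 & 1 & 0 & -2 & -1 & 1
\end{array}
\]
Let $U$ be the affine quotient, and let $P \to U$ be the GIT quotient for a character with $s, a, b > 0$. The involution $(s,a,b) \mapsto (-s-a-b,a,b)$ exchanges the weights of $u_i$ and $v_i$ and fixes the others. Let $P' \to U$ be the quotient for the transformed character. Statements about $P$ hold for $P'$ with $u$ and $v$ exchanged. Characters define line bundles on $P$, so the class of a complete curve is a linear form in $s,a,b$. The next lemma is a computation with weights, which we give at the end of the section.

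\begin{lemma}\label{toric}
The fivefold $P$ is smooth with trivial canonical bundle, and the class of any complete curve is a nonnegative combination of $s$, $a$ and $b$. The map $P \to U$ is birational. Its exceptional locus consists of three threefolds, lying over three affine lines that meet only at the origin of $U$.
\begin{enumerate}
\item $R_1 = \{x_2 = w_1 = 0\}$ and $R_2 = \{x_1 = w_2 = 0\}$ are copies of $\P^2 \times \A^1$. The lines in their planes have class $a$ and $b$, respectively. The map $P \rat P'$ is an isomorphism near the planes that do not lie over the origin.
\item $R_0 = \{v_1 = v_2 = 0\}$ is a $\P^1$-bundle over a surface, with fibers of class $s$; we call these \emph{$w$-lines}. It maps to $\A^1$ by $x_1x_2$. Over a nonzero point the fiber is $\P^1 \times \P^1$, ruled by $w$-lines and by \emph{$u$-lines} of class $2s+a+b$. Over zero it is a union of two Hirzebruch surfaces $\mathbb F_2$, ruled by $w$-lines, whose negative sections are lines in $R_1$ and $R_2$. The limit of the $u$-lines $\{w_2 = 0\}$ contains one of these sections.
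\end{enumerate}
\end{lemma}

Fix $n \geq 4$. Grade $\cO(U)$ by degree in the eight coordinates, and put $\bar Y = \operatorname{Proj} \cO(U)[t_0, \dots, t_n]$, with each $t_i$ of degree one. This is a normal projective variety of dimension $n+5$. Off the four-dimensional locus $\{t_0 = \dots = t_n = 0\}$, it is a bundle over $\P^n$ with fiber $U$. Let $T$ and $T'$ be the corresponding bundles with fibers $P$ and $P'$.

Let $Y \subset \bar Y$ be the intersection of five general members of $|\cO(d)|$, with $d$ large and divisible. It is a normal $n$-fold contained in the $U$-bundle. By Bertini's theorem, its preimages $V \subset T$ and $V' \subset T'$ are smooth projective varieties, and $\pi : V \to Y$ and $\pi' : V' \to Y$ are small. The canonical bundles of $T$ and $T'$ are pulled back from $\P^n$. By adjunction $K_Y$ is ample, with pullbacks $K_V$ and $K_{V'}$.

The theorem of Ravindra and Srinivas \cite[Theorem 1]{rs} states that the class group of a normal projective variety of dimension at least four restricts isomorphically to that of a general member of a basepoint-free ample linear system. Applying it five times and using smallness, we find that
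\begin{equation}\label{lef}
\Pic(T) \to \Pic(V) \text{ is an isomorphism.}
\end{equation}

Let $B_i \subset Y$ be the image of the part of $V$ lying in the bundle with fiber $R_i$. It is smooth and nonempty of dimension $n-4$, and is not contained in the zero section of the $U$-bundle. If $n \geq 5$, it is irreducible and meets the zero section. Choose $y_i \in B_i$ off the zero section. Let $\ell$ be the $u$-line $\{w_1 = 0\}$ over $y_0$, and let $p_1$, $p_2$ be points of the planes over $y_1$, $y_2$. Let $p_3 \in V$ be a general point. We define
\[ \nu : X \to V \]
to be the blow-up of $\ell$, $p_1$, $p_2$ and $p_3$, with exceptional divisors $E_0, \dots, E_3$. Let $X'$ be the blow-up of $V'$ at the same three points and along the line $\ell' = \{w_1 = 0\}$ over $y_0$.

\begin{lemma}\label{equivalent}
The varieties $X$ and $X'$ are $K$-equivalent and are not isomorphic.
\end{lemma}

\begin{proof}
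We have
\begin{equation}\label{can}
K_X = \nu^*\pi^*K_Y + (n-2)E_0 + (n-1)(E_1 + E_2 + E_3),
\end{equation}
and similarly for $X'$. So it suffices for the first claim to show that the ideals of $\ell$ and $\ell'$ agree on a common resolution. Trivialize the bundles near $y_0$. There $x_1x_2 \neq 0$, and $(x_1^2w_1 : w_2)$ defines compatible morphisms from both $V$ and $V'$ to $\P^1$. Each $u_iv_jw_k$ becomes invariant after multiplication by a power of $x_1$ or $x_2$. These invariants generate the ideal $(v_1,v_2)$ on $P$ and $(u_1,u_2)$ on $P'$, so the fibers over $y_0$ are reduced. Hence $\ell$ and $\ell'$ are the scheme-theoretic fibers over the same point of $Y \times \P^1$, and their ideals agree.

Both varieties have canonical model $Y$, so an isomorphism $X \to X'$ would induce an automorphism of $Y$. Among the divisors contracted to points of $Y$, only $E_3$ lies over a smooth point, so this automorphism fixes $\pi(p_3)$. As $\operatorname{Aut}(Y)$ is finite and $p_3$ is general, it is the identity. The natural map $X \rat X'$ would then be an isomorphism. But the line bundle of weight $(-1,1,0)$ has degree $-1$ on a general $u$-line, whereas on $V'$ it is nef over $Y$.
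\end{proof}

Let $C \subset X$ be an irreducible curve with $K_X \cdot C = 0$. Then
\begin{equation}\label{vertical}
E_j \cdot C = 0 \text{ for all } j, \text{ and } \nu(C) \text{ is a curve contracted by } \pi.
\end{equation}
Indeed, if $C$ lies in no $E_j$, every term of \eqref{can} is nonnegative on $C$. If $C \subset E_j$, every term other than that of $E_j$ vanishes on $C$. Let $e_j$ be a line in a fiber of $E_j \to \nu(E_j)$. Since $K_X \cdot e_j < 0$, a $K$-trivial contraction cannot contract $e_j$.

\begin{lemma}\label{noproj}
There is no $K$-trivial contraction from $X$ to a projective variety.
\end{lemma}

\begin{proof}
Let $\gamma_0$, $\gamma_1$, $\gamma_2$ be the strict transforms of a $w$-line over $y_0$, and of lines through $p_1$ and $p_2$ in their planes. The cycles $\gamma_i + e_i$ are orthogonal to all the $E_j$, and their images have classes $s$, $a$ and $b$. By Lemma~\ref{toric}, \eqref{lef} and \eqref{vertical}, every irreducible curve $C$ with $K_X \cdot C = 0$ satisfies
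\[ C \equiv d_0(\gamma_0 + e_0) + d_1(\gamma_1 + e_1) + d_2(\gamma_2 + e_2), \qquad d_i \geq 0. \]
A nef divisor of degree zero on $C$ therefore has degree zero on some $e_i$. Apply this to the pullback of an ample divisor from the target.
\end{proof}

\begin{lemma}\label{noanalytic}
If $n \geq 5$, there is no $K$-trivial contraction from $X$ to a complex space.
\end{lemma}

\begin{proof}
Let $f$ be one. Consider the effective $1$-cycles all of whose components are contracted by $f$. They form an open subset of the Chow variety, since a finite set has a Stein neighborhood. This subset is also closed, being the zero set of the integral of the pullback of a Hermitian form. So if $f$ contracts a curve, it contracts all components of its deformations and degenerations. We apply this to curves of $V$ that miss the centers of $\nu$, regarded as curves on $X$. Recall that each $B_i$ is irreducible of positive dimension.

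A line in a plane over $B_i$, for $i = 1,2$, can be moved towards a line through $p_i$. On $X$ the limit is $\gamma_i + e_i$, so no such line is contracted. A $w$-line can be moved towards the fiber over $y_0$, with limit $\gamma_0 + e_0$, so no $w$-line is contracted. A $u$-line can be moved into $\{w_2 = 0\}$ and then over the zero section. There it acquires a component that is a line in a plane, so no $u$-line is contracted.

Now let $C$ be any contracted curve, and use \eqref{vertical}. Suppose that $C$ misses the $E_j$. Then it lies on one of the surfaces $\P^2$, $\P^1 \times \P^1$ or $\mathbb F_2$ of Lemma~\ref{toric}. On that surface it moves, avoiding the centers of $\nu$, to a sum of curves already excluded. So $C \subset E_0$. The normal bundle of $\ell$ is $\cO^{n-3} \oplus \cO(-1)^2$, where the trivial part is tangent to the family of $u$-lines. The curves in $E_0$ with $E_0 \cdot C = 0$ are the sections given by subbundles $\cO \subset \cO^{n-3}$. These are limits of $u$-lines, a contradiction.
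\end{proof}

\begin{proof}[Proof of Theorem B]
The varieties $X$ and $X'$ are of general type by \eqref{can}. They are $K$-equivalent and non-isomorphic by Lemma~\ref{equivalent}. Lemmas \ref{noproj} and \ref{noanalytic} exclude contractions of $X$, and by symmetry those of $X'$.
\end{proof}

\begin{remarks}
When $n = 4$, the variety $Y$ misses the zero section, and the $u$-lines do not degenerate. The relation between them and the other three families of lines survives only numerically, through \eqref{lef}. This prevents a projective contraction but not an analytic one.

Theorem A reduces the derived equivalence of $K$-equivalent smooth fourfolds to a question about single flops. Theorem B shows that such a reduction has to allow non-projective spaces. The intermediate spaces may also be singular, and we make no claim about their derived categories.
\end{remarks}

\begin{proof}[Proof of Lemma~\ref{toric}]
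We denote a weight by the name of its coordinate. Exchanging the indices $1$ and $2$ is a symmetry, which exchanges $a$ and $b$. The linear forms $s$, $2s+a+b$, $a$, $b$, $s+a$, $s+b$ are positive precisely on the sets of weights
\[ \{w_1,w_2\},\ \{u_1,u_2\},\ \{u_1,v_1,x_1\},\ \{u_2,v_2,x_2\},\ \{u_1,x_1,w_2\},\ \{u_2,x_2,w_1\}, \]
respectively. So a semistable point has a nonzero coordinate in each set. Conversely, up to symmetry, the nonzero coordinates of any such point include $\{w_i,u_1,u_2\}$, $\{w_i,u_1,x_2\}$ or $\{w_1,u_1,v_2\}$. Each of these triples is a basis of $\Z^3$ whose cone contains the positive octant. This determines the semistable locus and shows that the torus acts freely on it. It also shows that every character in the open octant is ample on $P$, which gives the claim about curve classes. The canonical bundle is trivial because the weights sum to zero.

Take a semistable point outside $R_0 \cup R_1 \cup R_2$. Some $u_i$, some $v_j$ and some $w_k$ are nonzero. We show that the weights of its nonzero coordinates positively span $\R^3$, so that it is stable for the trivial character and $P \to U$ is an isomorphism near it. If $x_1x_2 \neq 0$, this holds because $u_i + v_j + w_k$ is a multiple of $x_1 = -x_2$. If $x_1 = x_2 = 0$, then $w_1w_2 \neq 0$ and, up to symmetry, $u_1v_2 \neq 0$; we use the relation $2u_1 + 2v_2 + w_1 + w_2 = 0$. If $x_1 \neq 0$ and $x_2 = 0$, then $w_1 \neq 0$ and one of $u_1v_2$, $u_2v_1$, $u_2v_2$ is nonzero; we use the relations
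\[ u_1 + v_2 + x_1 + w_1 = u_2 + v_1 + x_1 + w_1 = u_2 + v_2 + 2x_1 + w_1 = 0. \]
In each case the weights involved span $\R^3$.

On $R_1$, semistability means that $u_2w_2 \neq 0$ and $(u_1,v_1,x_1) \neq 0$. So $R_1 = \P^2 \times \A^1$, with coordinates $(u_1 : v_1 : x_1)$ and $u_2v_2w_2$. Where the invariant $u_2v_2w_2$ is nonzero, the semistable loci for $P$ and $P'$ are both given by $(u_1,v_1,x_1) \neq 0$. This proves (1). Each of the invariants $x_1x_2$, $u_2v_2w_2$, $u_1v_1w_1$ vanishes on two of the $R_i$ and is the coordinate on the image of the third, so these images meet only at the origin.

On $R_0$, semistability means that none of the pairs $(w_1,w_2)$, $(u_1,u_2)$, $(u_1,x_1)$, $(u_2,x_2)$ vanishes. Forgetting $w$ makes $R_0$ a $\P^1$-bundle over a surface. Where $x_1x_2 \neq 0$ we may set $x_1 = 1$, and the fibers over $\A^1$ are $\P^1 \times \P^1$ with coordinates $(u_1 : u_2)$ and $(w_1 : w_2)$. The classes of the rulings are read off from the weights. On $\{x_1 = 0\}$ we may set $u_1 = 1$. The remaining coordinates $u_2, x_2, w_1, w_2$ have $(s,b)$-weights $(0,1), (0,1), (1,0), (1,-2)$. This is $\mathbb F_2$, and its negative section $\{w_2 = 0\}$ is a line in $R_2$ lying in the closure of the $u$-lines $\{w_2 = 0\}$. The component $\{x_2 = 0\}$ is symmetric, and (2) follows.
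\end{proof}

\begin{thebibliography}{99}

\bibitem{artin}
M.~Artin, \emph{Algebraization of formal moduli: II. Existence of modifications}, Ann. of Math. (2) \textbf{91} (1970), 88--135.

\bibitem{bchm}
C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{casagrande}
C.~Casagrande, \emph{Contractible classes in toric varieties}, Math. Z. \textbf{243} (2003), 99--126.

\bibitem{fujiki}
A.~Fujiki, \emph{On the blowing down of analytic spaces}, Publ. Res. Inst. Math. Sci. \textbf{10} (1975), 473--507.

\bibitem{fujinomiyamoto}
O.~Fujino and K.~Miyamoto, \emph{Nakai--Moishezon ampleness criterion for real line bundles}, Math. Ann. \textbf{385} (2023), 459--470.

\bibitem{kanemitsu}
A.~Kanemitsu, \emph{Mukai pairs and simple $K$-equivalence}, Math. Z. \textbf{302} (2022), 2037--2057.

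\bibitem{subadjunction}
Y.~Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. \textbf{120} (1998), 893--899.

\bibitem{kawamataequiv}
Y.~Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. \textbf{61} (2002), 147--171.

\bibitem{kawamataflops}
Y.~Kawamata, \emph{Flops connect minimal models}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 419--423.

\bibitem{kawamatasurvey}
Y.~Kawamata, \emph{Birational geometry and derived categories}, Surveys in Differential Geometry, vol.~22, International Press, 2018, pp.~291--317.

\bibitem{kmm}
Y.~Kawamata, K.~Matsuda, and K.~Matsuki, \emph{Introduction to the minimal model problem}, Algebraic geometry, Sendai, 1985, Adv. Stud. Pure Math., vol.~10, North-Holland, 1987, pp.~283--360.

\bibitem{keel}
S.~Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. (2) \textbf{149} (1999), 253--286.

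\bibitem{kollarflops}
J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. \textbf{113} (1989), 15--36.

\bibitem{kollarrational}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{km}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{rs}
G.~V. Ravindra and V.~Srinivas, \emph{The Grothendieck--Lefschetz theorem for normal projective varieties}, J. Algebraic Geom. \textbf{15} (2006), 563--590.

\bibitem{villalobos}
D.~Villalobos-Paz, \emph{Moishezon spaces and projectivity criteria}, arXiv:2105.14630.

\bibitem{wang}
C.-L. Wang, \emph{$K$-equivalence in birational geometry}, arXiv:math/0204160.

\bibitem{zhang}
N.~Zhang and S.~Zhang, \emph{Counterexamples to the inequality part of the DK conjecture in every dimension at least three}, arXiv:2612.01502.

\end{thebibliography}

\end{document}
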